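\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\Har}{\mathrm{Har}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\un}{\mathrm{un}}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Cinf}{\mathbb{C}_\infty}
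\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frH}{\mathfrak{H}}
\newcommand{\vep}{\varepsilon}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}

\title[Eichler--Shimura isomorphism in arbitrary rank]{On the Eichler--Shimura isomorphism for Drinfeld modular forms of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the ring of elements of a global function field which are regular outside a fixed place, and let $r\geq 2$. We show that the compactly supported cohomology of the Drinfeld modular variety of rank $r$, with coefficients in any polynomial representation of the universal motive, is a uniformizable crystal concentrated in degree $r-1$. For the symmetric powers of the $(r-1)$-st exterior power, its Betti realization is dual to a space of Drinfeld cusp forms. This extends B\"ockle's Eichler--Shimura isomorphism from rank two to every rank. We also prove a congruence relation at each prime not dividing the level, and express the characteristic polynomial of the Hecke operator there as a product over Drinfeld modules over finite fields.
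\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

Let $F$ be a global function field of characteristic $p$ with constant field $\bF_q$. Fix a place $\infty$ of $F$, and let $A$ be the ring of elements regular outside $\infty$. We write $F_\infty$ for the completion, $\Cinf$ for its completed algebraic closure and $\bA_f=\hat{A}\otimes_AF$ for the finite ad\`eles. Fix an integer $r\geq 2$, an open subgroup $K\subseteq\GL_r(\hat{A})$ and a nonzero ideal $\frn\subseteq A$ such that $K$ contains the principal congruence subgroup $K(\frn)$.

The arithmetic of elliptic cusp forms rests on their appearance in the cohomology of modular curves. For Drinfeld cusp forms of rank two, the corresponding theorem is due to B\"ockle \cite{Boe1}. Using the theory of crystals \cite{BP}, he attached a motive to the space of cusp forms of each weight and identified its Betti realization with the dual of that space. The Galois representations and Hecke characters of Drinfeld eigenforms \cite{Boe1,Boe2} and the trace formula of de Vries \cite{dV} are consequences of this isomorphism.

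Drinfeld modular forms of arbitrary rank have been given foundations by Pink \cite{Pin} and Basson--Breuer--Pink \cite{BBP}, and Hartl--Yu \cite{HY} related their Hecke eigensystems modulo a prime to a division algebra. On the combinatorial side, Gr\"af \cite{Grf} and B\"ockle--Gr\"af--Kaiser \cite{BGK} studied a conjectural description of cusp forms of rank three by harmonic cocycles, and B\"ockle--Venkata \cite{BV} determined the homotopy type of the unstable part of the building. To our knowledge, the literature contains no Eichler--Shimura isomorphism for any $r\geq 3$. The proof in rank two uses the smooth compactification of a curve and the Riemann--Roch theorem, whereas the Satake compactification in higher rank is singular in general.

One also has to find the right coefficients. In rank two they are the symmetric powers of the motive $M$ of the universal Drinfeld module. Hattori \cite{Hat} showed, for $A=\bF_q[t]$, that a Drinfeld module of rank two becomes isomorphic to its Taguchi dual \cite{Tag} once $\bigwedge^2M$ is identified with the Carlitz motive, and used this to put the Kodaira--Spencer isomorphism in its classical shape. For $r\geq3$ the dual has dimension $r-1$, so there is no such autoduality. It turns out that cusp forms belong to the dual, whose motive is $\bigwedge^{r-1}M$ up to a twist of rank one.

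To state the result, let $Y_K$ be the moduli stack over $A[1/\frn]$ of Drinfeld modules $E$ of rank $r$ and level $K$. Let $Z_K\to Y_K$ be the $\Gm$-torsor of trivializations of the line bundle underlying $E$. Then $Z_K$ is a smooth affine scheme for every $K$. For a polynomial representation $V$ of $\GL_r$ over $\bF_q$, consider the $A$-crystals over $F$
\[
\bH^i_c(Y_K,V):=R^{i+1}s_!\,V(M),\qquad s:Z_{K,F}\to\Spec(F).
\]
The shift accounts for the fiber $\Gm$: at principal level, where $Y_K$ is a scheme, this is the $i$-th compactly supported cohomology of $Y_{K,F}$. We use the same convention for \'etale cohomology. For integers $k\geq r$ and $m\geq k-r+1$, put
\[
\textstyle V_{k,m}=\Sym^{k-r}(\bigwedge^{r-1})\otimes(\bigwedge^r)^{\otimes(m-k+r-1)},
\]
and let $S_{k,m}(K)$ be the space of cusp forms of rank $r$, weight $k$, type $m$ and level $K$. Every type modulo $q-1$ occurs. Let $\Har_K(V)$ be the finite projective $A$-module of harmonic cocycles of Definition \ref{DfnHar}. The Hecke operators are normalized in \S\ref{SecDMV}.

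\begin{thm}\label{ThmMain}
\begin{enumerate}
\item (Theorem \ref{ThmUnif}) We have $\bH^i_c(Y_K,V)=0$ for $i\neq r-1$. The crystal $\bH^{r-1}_c(Y_K,V)$ is uniformizable, and its Betti realization $\bH^{r-1}_c(Y_K,V)_B$ is the dual of $\Har_K(V)$.

\item (Theorem \ref{ThmES}) There is a Hecke equivariant isomorphism
\[
\Cinf\otimes_A\bH^{r-1}_c(Y_K,V_{k,m})_B\simeq S_{k,m}(K)^\vee.
\]

\item (Theorem \ref{ThmGalois}) For a nonzero ideal $\fra\subseteq A$, let $\cV_\fra$ be the \'etale sheaf of $A/\fra$-modules $V(\Hom_{\bF_q}(E[\fra],\bF_q))$. Then $H^i_c(Y_{K,\bar{F}},\cV_\fra)$ vanishes for $i\neq r-1$, and
\[
H^{r-1}_c(Y_{K,\bar{F}},\cV_\fra)\simeq\Hom_A(\Har_K(V),A/\fra).
\]
For a maximal ideal $\frl$, the resulting Galois representation on $A_\frl\otimes_A\Har_K(V)$ is unramified, with arithmetic Frobenius $T_\frp$, at each $\frp\nmid\frn$ such that $T_\frp$ is invertible modulo $\frl$. Almost all $\frp$ have this property.

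\item (Theorem \ref{ThmTrace}) For every maximal ideal $\frp\nmid\frn$, we have
\[
\det(1-XT_\frp\mid S_{k,m}(K))=\prod_x\det\bigl(1-X^{[k(x):k(\frp)]}V_{k,m}(\pi_x)\bigr)^{(-1)^r}
\]
in $A[[X]]$. Here $x$ runs over the closed points of $Z_{K,k(\frp)}$, and $\pi_x$ is the Frobenius endomorphism of the motive of the Drinfeld module at $x$.
\end{enumerate}
\end{thm}

For $r=2$ and $V=V_{k,m}$, the prototypes of these statements are in \cite{Boe1,Boe2,dV}. Note that (4) determines the eigenvalues of $T_\frp$ which are nonzero, with their multiplicities. Traces alone would not do so in characteristic $p$.

The proof takes place on the open variety. By Grothendieck duality, the crystal is dual to the part $N$ of a module of algebraic top differential forms on which a Cartier operator is not nilpotent. Residues along the chambers of the Bruhat--Tits building map $N$ to harmonic cocycles. A form fixed by the Cartier operator is bounded, and a bounded form is determined by its residues. This gives an upper bound for the rank of $N$. In the other direction, we sum logarithmic forms over an arithmetic group to obtain Poincar\'e series with coefficients in a Tate algebra. They are algebraic modulo every nonzero ideal of $A$, which forces them to come from $N$, and their residues generate all harmonic cocycles. The same two tools compare cusp forms with harmonic cocycles, as Teitelbaum \cite{Tei} did in rank two.

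In \S\ref{SecDMV} we set up modular varieties and modular forms, and characterize cusp forms by their growth. The duality with the Cartier operator is the subject of \S\ref{SecCartier}. Harmonic cocycles, residues and Poincar\'e series are treated in \S\ref{SecRes}. We prove Theorem \ref{ThmMain} in \S\ref{SecES}, which ends with a closed formula for the trace of $T_t$ over $\bF_q[t]$.

\section{Drinfeld modular varieties and Drinfeld modular forms}\label{SecDMV}

A tensor product without subscript is taken over $\bF_q$, unless it is an evident extension of scalars. Let $\cO_\infty\subseteq F_\infty$ be the valuation ring and $\varpi$ a uniformizer. We normalize the absolute value by $|\varpi|^{-1}=\#(\cO_\infty/\varpi)$. For an $\bF_q$-algebra $B$, we let $\sigma$ act on $B\otimes A$ by $b\otimes a\mapsto b^q\otimes a$. The letter $c$ denotes positive constants which may change from line to line.

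\subsection{Drinfeld modular varieties}\label{SubsecDMV}

A point of $Z_K$ with values in an $A[1/\frn]$-algebra $B$ is a Drinfeld module $\varphi:A\to B\{\tau\}$ with a level $K$ structure, where $\varphi_a$ has degree $r\deg(a)$ and invertible leading coefficient for $a\neq0$. The scheme $Z_K$ is affine and smooth of relative dimension $r$, and the maps which change the level are finite \'etale away from the level \cite[\S5]{Dri}. The group $\Gm$ acts by conjugating $\varphi$, with quotient $Y_K$.

We call $K$ principal if $K=K(\frn)$ with $\frn\neq A$. Then $Y_K$ is an affine scheme, and the coordinate of a nonzero torsion point gives $Z_K\simeq Y_K\times\Gm$.

Put $W=F^r$ and $W_\infty=F_\infty^r$. Let $\frH=\frH_r\subseteq\Cinf^r$ be the rigid analytic space of $F_\infty$-linear injections $z:W_\infty\to\Cinf$. It is the cone over the Drinfeld symmetric space. We let $\GL(W_\infty)$ act by $\gamma z=z\circ\gamma^{-1}$, regard each $\ell\in W_\infty$ as the function $z\mapsto z(\ell)$, and put $dz=dz_1\wedge\cdots\wedge dz_r$. For $g\in\GL_r(\bA_f)$, set
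\[
\Lambda_g=W\cap g\hat{A}^r,\qquad\Gamma_g=\GL(W)\cap gKg^{-1}.
\]
Attaching to $(z,g)$ the Drinfeld module with lattice $z(\Lambda_g)$ gives
\[
Z_K(\Cinf)=\GL(W)\backslash(\frH\times\GL_r(\bA_f)/K)
\]
\cite[\S6]{Dri}. This is a finite disjoint union of connected components $Z_g=\Gamma_g\backslash\frH$.

If $K$ is principal, then $\det(\Gamma_g)=1$ and every finite subgroup of $\Gamma_g$ is a $p$-group. Indeed, the characteristic polynomial of an element of finite order has coefficients in $\bF_q$ and is congruent to $(X-1)^r$ modulo $\frn$.

\subsection{Motives and Hecke correspondences}\label{SubsecMotive}

Write $Z_K=\Spec(B)$. The motive of the universal Drinfeld module $E$ is $M=B\{\tau\}$, on which $a\in A$ acts by right multiplication by $\varphi_a$. It is a projective $B\otimes A$-module of rank $r$, and left multiplication by $\tau$ is $\sigma$-linear.

A polynomial representation $V$ of $\GL_r$ is a finite-dimensional representation of the algebraic monoid of $r\times r$ matrices. It can be applied to projective modules of rank $r$ and to all linear maps between them, compatibly with base change. Thus $V(M)$ is a finite projective $B\otimes A$-module with a $\sigma$-linear endomorphism $\tau$.

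Let $h\in\GL_r(\bA_f)$ have entries in $\hat{A}$, and write $KhK=\coprod_ih_iK$. Over $F$ we have finite \'etale maps
\[
p_1,p_2:Z_{K\cap hKh^{-1}}\to Z_K,\qquad p_1(z,g)=(z,gh),\quad p_2(z,g)=(z,g),
\]
and an isogeny $\alpha:p_1^*E\to p_2^*E$ coming from $\Lambda_{gh}\subseteq\Lambda_g$. It induces $\alpha^*:p_2^*V(M)\to p_1^*V(M)$. The Hecke operator $T_h$ acts on cohomology by $\Tr_{p_1}\circ\alpha^*\circ p_2^*$. For $\frp\nmid\frn$ we write $T_\frp=T_h$, where $h=\mathrm{diag}(\varpi_\frp,1,\ldots,1)$ and $\varpi_\frp$ is a uniformizer at $\frp$. In this case the kernel of $\alpha$ is locally isomorphic to $A/\frp$.

\subsection{Drinfeld modular forms}\label{SubsecDMF}

Assume that $K$ is principal, and put $\Gamma=\Gamma_g$. Let $f$ be a $\Gamma$-invariant holomorphic function on $\frH$ which is homogeneous of degree $-k$. For a decomposition $W=Fe\oplus W'$, write $z=(x,y)$, where $x=z(e)$ and $y$ is the restriction of $z$ to $F_\infty\otimes_FW'$. The translations $e\mapsto e+\lambda$ in $\Gamma$ form a lattice $\Lambda'\subseteq W'$, and $f$ has a Laurent expansion
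\[
f=\sum_{j\in\bZ}f_j(y)u^j,\qquad u=\exp_{y(\Lambda')}(x)^{-1}.
\]
Following \cite{BBP}, we call $f$ a modular form of weight $k$ if $f_j=0$ for all $j<0$ and all such decompositions. It is a cusp form if moreover $f_0=0$ for all of them. Only finitely many decompositions need to be checked.

The comparison theorem of \cite[Part II]{BBP} identifies modular forms of weight $k$ with sections of the $k$-th power of the Hodge bundle on a component of the Satake compactification. This variety is projective, the Hodge bundle is ample, and $E$ extends to it as a generalized Drinfeld module of positive rank everywhere \cite{Pin}. Fix $a\in A\setminus\bF_q$. We need the following two consequences.
\begin{itemize}
\item[(M1)] Modular forms are regular functions on the algebraic variety $Z_g$, and they generate its function field.
\item[(M2)] Every modular form is integral over the $\Cinf$-algebra generated by the coefficients of $\varphi_a$.
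\end{itemize}
The second holds because the coefficients of positive weight have no common zero on the compactification.

\begin{dfn}\label{DfnCusp}
For arbitrary $K$, let $S_{k,m}(K)$ be the space of families $(f_g)_{g\in\GL_r(\bA_f)/K}$ of cusp forms of weight $k$, for some principal level, such that
\[
f_{\gamma g}(\gamma z)=\det(\gamma)^mf_g(z)\qquad(\gamma\in\GL(W)).
\]
We define $(T_hf)_g=\sum_if_{gh_i}$.
\end{dfn}

The next lemma is the form of the Kodaira--Spencer isomorphism that we use. Compare \cite{Gek,Hat}.

\begin{lem}\label{LemKS}
If $K$ is principal, then $dz$ is an algebraic differential form on $Z_g$.
\end{lem}
\begin{proof}
By (M1) there are modular forms $g_1,\ldots,g_r$ with $dg_1\wedge\cdots\wedge dg_r=J\,dz\neq0$. The function $J$ is homogeneous and $\Gamma$-invariant. The $g_i$ are holomorphic in $(u,y)$ near $u=0$, and $du\wedge dy=-u^2dx\wedge dy$ for the top form $dy$ in the variables $y$. Hence $J$ is a modular form. Thus $dz$ is a rational form, and it is regular since it is holomorphic.
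\end{proof}

Let $\|\cdot\|$ be the maximum norm on $W_\infty$. For $z\in\frH$, choose a basis $\ell_1,\ldots,\ell_r$ of $W_\infty$ which is orthogonal for the norm $|z(\cdot)|$, and put
\[
\vol(z)=\frac{\prod_i|z(\ell_i)|}{|\det(\ell_1,\ldots,\ell_r)|},\qquad\mu(z)=\min_{\|\ell\|=1}|z(\ell)|.
\]
For an arbitrary basis the first quotient is at least $\vol(z)$. For an ordered basis $b=(\ell_1,\ldots,\ell_r)$ of $W_\infty$, consider the domain
\[
U(b)=\{z\in\Cinf^r : |\varpi z(\ell_1)|<|z(\ell_r)|<\cdots<|z(\ell_1)|\}\subseteq\frH.
\]
The basis $b$ is orthogonal for every $z\in U(b)$. The union $\frH^\circ$ of all $U(b)$ consists of the points $z$ whose norm takes $r$ classes of nonzero values modulo $|\varpi|^{\bZ}$. For $n\geq0$, we say that a holomorphic function $f$ on $\frH$ has growth $n$ if
\begin{equation}\label{EqnGrowth}
|f(z)|\leq c\,\vol(z)^{-1}\mu(z)^{-n}\qquad(z\in\frH^\circ).
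\end{equation}
This condition does not depend on the coordinates of $W_\infty$.

\begin{lem}\label{LemGrowth}
Let $K$ be principal and $n\geq0$. A $\Gamma$-invariant holomorphic function $f$ which is homogeneous of degree $-r-n$ is a cusp form if and only if it has growth $n$.
\end{lem}
\begin{proof}
Suppose that $f$ has growth $n$, and fix $y\in\frH^\circ_{r-1}$. Let $R\in|\Cinf^\times|$ be large and not a value of $|y(\cdot)|$. Then $|f|\leq c/R$ on the circle $|x|=R$. This circle maps onto a circle $|u|=\mathrm{const}$ whose radius tends to zero as $R\to\infty$. Hence $f_j(y)=0$ for $j\leq0$. By the identity theorem, $f$ is a cusp form.

Conversely, let $f$ be a cusp form and let $\Delta$ be the leading coefficient of $\varphi_a$. Since $\Delta$ has no zero on $\frH$ and has finite order at each boundary component, $f^j/\Delta$ is a modular form for some $j\geq1$.

Put $\Lambda=z(\Lambda_g)$, and assume first that a shortest nonzero vector $\lambda_0\in\Lambda$ has absolute value one. Then $\exp_\Lambda$ and its inverse series have integral coefficients, so the coefficients of $\varphi_a$ are bounded independently of $z$. By (M2), we get $|f|^j\leq c|\Delta|$.

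We have $|\Delta|=|a|\prod_v|\exp_\Lambda(v)|^{-1}$, where $v$ runs over shortest representatives of the nonzero classes of $a^{-1}\Lambda/\Lambda$. Such a $v$ satisfies $|v|\geq|a|^{-1}$, and $|1-v/\lambda|\geq\max(1,|v/\lambda|)$ for all nonzero $\lambda\in\Lambda$. Using $rj-1$ fixed nonzero $A$-multiples of $\lambda_0$ in the product for $\exp_\Lambda$, we find $|\exp_\Lambda(v)|\geq c|v|^{rj}$. Thus $|\Delta|\leq cR^{-rj}$, where $R=\max_v|v|$.

Let $D=\{w\in W_\infty : |z(w)|\leq R\}$. The open subgroup $\Lambda_g+D$ contains $a^{-1}\Lambda_g$, and by induction it contains the dense subgroup $\Lambda_g[1/a]$. So it equals $W_\infty$. Since the Haar measure of $D$ is at most $R^r/\vol(z)$, it follows that $R^r\geq c\,\vol(z)$. Therefore $|f(z)|\leq c\,\vol(z)^{-1}$.

By homogeneity, $|f(z)|\leq c\,\vol(z)^{-1}|\lambda_0|^{-n}$ for every $z$. As $\Lambda_g$ is discrete in $W_\infty$, we have $|\lambda_0|\geq c\,\mu(z)$, and (\ref{EqnGrowth}) follows.
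\end{proof}

\section{Crystals and the Cartier operator}\label{SecCartier}

\subsection{Duality on a smooth affine variety}

Recall from \cite{BP} that a $\tau$-sheaf on a scheme $Z$ is a coherent sheaf on $Z\times\Spec(A)$ with a $\sigma$-linear endomorphism $\tau$. A nil-isomorphism is a morphism such that $\tau$ is nilpotent on its kernel and cokernel. Inverting the nil-isomorphisms gives the category of $A$-crystals.

Let $L$ be a perfect $\bF_q$-algebra and put $R=L\otimes A$. Let $Z=\Spec(B)$ be smooth over $L$ of pure relative dimension $d$. We denote by $\cC$ the $q$-Cartier operator on $\Omega^d_{B/L}$. In invertible \'etale coordinates $s=(s_1,\ldots,s_d)$, with $\dlog s=\bigwedge_ids_i/s_i$, it is the additive map given by
\[
\cC(\beta^qs^\nu\dlog s)=\begin{cases}\beta s^{\nu/q}\dlog s&(\nu\in q\bZ^d),\\0&(\text{otherwise})\end{cases}
\]
for any function $\beta$. It does not depend on the coordinates. The same formula defines $\cC$ on smooth rigid analytic spaces over $\Cinf$.

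For a locally free $\tau$-sheaf $\cF$ on $Z$, put
\[
\cD=\Hom_{B\otimes A}(\cF,\Omega^d_{B/L}\otimes A),\qquad\kappa(\eta)=(\cC\otimes1)\circ\eta\circ\tau.
\]
Then $\kappa$ is a $\sigma^{-1}$-linear endomorphism of the $R$-module $\cD$. This operator is the one in Anderson's trace formula \cite{And2}.

\begin{prop}\label{PropDuality}
Suppose that $L$ is a perfect field.
\begin{enumerate}
\item There is a unique finitely generated $\kappa$-stable $R$-submodule $N\subseteq\cD$ such that $\kappa$ is injective on $N$, and $\cD/N$ is torsion-free with $\kappa$ locally nilpotent on it. It is a projective direct summand of $\cD$. Its formation is functorial in $(\cD,\kappa)$ and commutes with extensions of perfect fields.
\item For $s:Z\to\Spec(L)$, the crystal $R^is_!\cF$ vanishes if $i\neq d$. The crystal $R^ds_!\cF$ is represented by $N^\vee=\Hom_R(N,R)$ with $\tau(\psi)=\sigma\circ\psi\circ\kappa$.
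\end{enumerate}
\end{prop}
\begin{proof}
The ring $R$ is a Dedekind domain. Let $Q$ be its fraction field. The module $\cD$ is a direct summand of a finite free $B\otimes A$-module, hence of a free $R$-module. Thus any saturated submodule of finite rank is a finite projective direct summand.

Let $\bar{Z}$ be a projective closure of $Z$ and $D$ its hyperplane section at infinity. Choose a coherent extension $\bar{\cF}$ of $\cF$ without $D$-torsion such that $\tau(\bar{\cF})\subseteq\bar{\cF}(-D)$. By the construction of $Rs_!$ in \cite{BP}, the crystal $R^is_!\cF$ is represented by each of the finite $R$-modules
\[
H^i_j=H^i(\bar{Z}\times\Spec(A),\bar{\cF}(-jD))\qquad(j\geq0).
\]
For $j'\geq j$, a power of $\tau$ maps $\bar{\cF}(-jD)$ into $\bar{\cF}(-j'D)$. Hence the transition map $H^i_{j'}\to H^i_j$ has an inverse up to a power of $\tau$.

Let $\omega^\bullet$ be the dualizing complex of $\bar{Z}\times\Spec(A)$ relative to $R$. Grothendieck duality \cite{RD} gives exact sequences
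\[
0\to\Ext^1_R(H^{i+1}_j,R)\to\Ext^{-i}(\bar{\cF}(-jD),\omega^\bullet)\to\Hom_R(H^i_j,R)\to0.
\]
The direct limit over $j$ of the middle term is the corresponding Ext group on the affine scheme $Z\times\Spec(A)$, where $\omega^\bullet=\Omega^d[d]$. This is $\cD$ for $i=d$ and zero otherwise. As $\cD$ is torsion-free, the limit of the left term is always zero.

It follows that deep enough transition maps kill the torsion of $H^i_{j'}$, and are zero when $i\neq d$. So $R^is_!\cF=0$ for $i\neq d$, and $R^ds_!\cF$ is represented by $H^d_j$ modulo torsion for large $j$. Moreover
\[
\cD=\varinjlim_jN_j,\qquad N_j=\Hom_R(H^d_j,R).
\]
The transpose of $\tau$ corresponds to $\kappa$, since the Cartier operator is the trace map of the Frobenius morphism in duality theory.

By Fitting's lemma, $Q\otimes_RN_j$ is the direct sum of a part on which $\kappa$ is bijective and a part on which it is nilpotent. The transition maps identify the bijective parts. Let $N$ be the intersection of $\cD$ with their common image in $Q\otimes_R\cD$. It has the properties in (1). These properties show that $Q\otimes_RN$ is the largest finite-dimensional subspace on which $\kappa$ is bijective. This gives uniqueness and functoriality, and the properties persist under extension of $L$.

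For large $j$, the image $N_j'\subseteq\cD$ of $N_j$ contains $N$. The kernel of $N_j\to N'_j$ and the quotient $N'_j/N$ are projective, and $\kappa$ is nilpotent on both. Dualizing gives nil-isomorphisms $N^\vee\leftarrow(N'_j)^\vee\to N_j^\vee$, which prove (2).
\end{proof}

We call $N$ the core of $\cD$. For any nonzero ideal $\fra\subseteq A$, part (1) gives
\begin{equation}\label{EqnFixed}
(\cD/\fra\cD)^{\kappa=1}=(N/\fra N)^{\kappa=1}.
\end{equation}

\subsection{Case of Drinfeld modular varieties}\label{SubsecCoreDMV}

For an $A[1/\frn]$-algebra $L$, let $\cD_L$ be the module $\cD$ for $Z_{K,L}$ and $\cF=V(M)$. It makes sense for any $L$ and commutes with base change. If $L$ is a perfect field, let $N_L$ be its core. When $L$ contains $F$, the transpose of the Hecke operator on cohomology is
\begin{equation}\label{EqnHeckeD}
T_h(\eta)=\Tr_{p_2}\bigl(p_1^*\eta\circ\alpha^*\bigr).
\end{equation}
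It commutes with $\kappa$, since the $p_i$ are \'etale and $\alpha^*$ commutes with $\tau$. Hence it preserves $N_L$.

If $K'\subseteq K$ is principal with level invertible in $L$, then $\cD_L$ and $N_L$ are the $K/K'$-invariants of the same modules for $K'$. This follows from \'etale descent and the characterization of the core.

The action of $\Gm$ gives a grading $\cD_L=\bigoplus_j\cD_L^j$. The operator $\kappa$ sends degree $j$ to degree $j/q$, or to zero if $q\nmid j$. Thus $N_L\subseteq\cD_L^0$. If $K$ is principal, exterior multiplication by the invariant differential of $\Gm$ identifies the module $\cD$ of $Y_{K,L}$ with $\cD^0_L$, compatibly with $\kappa$ and $T_h$. This reflects the fact that the compactly supported cohomology of $\Gm$ is the unit crystal in degree one, which justifies the shift in the definition of $\bH^i_c(Y_K,V)$.

\section{Harmonic cocycles and residues}\label{SecRes}

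\subsection{Harmonic cocycles}

Let $\sX$ be the Bruhat--Tits building of $\mathit{PGL}(W_\infty)$. Its points are the homothety classes of norms on $W_\infty$, and it is contractible of dimension $r-1$. An ordered basis $b=(\ell_1,\ldots,\ell_r)$ defines the apartment $\sX_b$ of norms for which $b$ is orthogonal. The logarithms of the norms of the $\ell_i$ identify $\sX_b$ with $\mathbb{R}^r/\mathbb{R}$, and we use this to orient it.

For an abelian group $P$, let $\Har(P)$ be the group of locally finite $(r-1)$-cycles on $\sX$ with coefficients in $P$. These are the harmonic cocycles: alternating functions on oriented chambers whose sum around each face of codimension one is zero. Each apartment defines an element $[\sX_b]\in\Har(\bZ)$.

Let $K$ be principal and $\Gamma=\Gamma_g$. If $b$ is a basis of $W$, the vectors $\gamma\ell_i$ for $\gamma\in\Gamma$ lie in a fixed $A$-lattice. Hence their norms are bounded below, and
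\begin{equation}\label{EqnDiscrete}
\textstyle\prod_i\|\gamma\ell_i\|\to\infty\quad\text{as $\gamma$ leaves every finite subset of $\Gamma$.}
\end{equation}
Since $\det(\gamma)=1$, each chamber therefore lies in $\sX_{\gamma b}$ for only finitely many $\gamma$.

\begin{prop}\label{PropSteinberg}
Let $K$ be principal. There is a finitely generated projective $\bZ[\Gamma]$-module $\St$ such that $\Har(P)^\Gamma\simeq\St\otimes_{\bZ[\Gamma]}P$, functorially in the $\Gamma$-module $P$. The group $\Har(P)^\Gamma$ is generated by the elements
\[
[b,v]=\sum_{\gamma\in\Gamma}[\sX_{\gamma b}]\otimes\gamma v,
\]
where $b$ is a basis of $W$ and $v\in P$.
\end{prop}

The case $r=2$ goes back to Serre and Teitelbaum \cite{Tei}. The homotopy equivalence in the proof is due to B\"ockle--Venkata \cite{BV}, after Quillen and Grayson \cite{Gra}. We give an argument for it because we need to follow the apartments. The classes of apartments are the modular symbols studied by Kondo--Yasuda \cite{KY}.

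\begin{proof}
The stabilizer $\Gamma_\varsigma$ of a simplex $\varsigma$ is a finite $p$-group which fixes $\varsigma$ pointwise. Let $\sX_\un$ be the union of the convex subcomplexes $\sX^\gamma$ for $\gamma\neq1$. There are finitely many $\Gamma$-orbits of simplices outside $\sX_\un$. Indeed, a vertex defines a vector bundle on the curve with function field $F$. By reduction theory \cite{Hd,Gra}, outside finitely many orbits its Harder--Narasimhan polygon has a large break. The Riemann--Roch theorem then gives a nonzero endomorphism of square zero vanishing along $\frn$ and $\infty$, hence an element of $\Gamma\setminus\{1\}$ fixing the star of the vertex.

We use the geodesic flow $\vartheta_s$ $(s\geq0)$ attached to a flag $0=W_0\subset W_1\subset\cdots$ of $W$. In an orthogonal basis adapted to the flag, it multiplies the norm of a basis vector belonging to the $i$-th step by $e^{is}$. It commutes with the stabilizer of the flag and moves each point by a distance proportional to $s$. If $(\gamma-1)W_i\subseteq W_{i-1}$ for all $i$, the operator norms satisfy
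\begin{equation}\label{EqnFlow}
\|\gamma-1\|_{\vartheta_sx}\leq e^{-s}\|\gamma-1\|_x,
\end{equation}
and $\gamma$ fixes $x$ exactly when $\|\gamma-1\|_x\leq1$.

First we show $H^*_c(\sX_\un,\bZ)=0$. Let $\Gamma_0\neq1$ be a finite subgroup of $\Gamma$. Take a central element $\gamma\neq1$ of $\Gamma_0$ and the flag of kernels of the powers of $\gamma-1$. The flow gives a map $\sX^{\Gamma_0}\times[0,\infty)\to\sX^{\Gamma_0}$. It is proper by (\ref{EqnFlow}), because $\|\gamma-1\|_x$ is bounded below on compact sets. It is the identity at $s=0$, and its source has no compactly supported cohomology. So $H_c^*(\sX^{\Gamma_0},\bZ)=0$. Every nonempty intersection of members of the locally finite covering $\{\sX^\gamma\}$ of $\sX_\un$ has this form, and the Mayer--Vietoris spectral sequence gives the claim.

The compactly supported cochain complex of $\sX_\un$ is thus a bounded acyclic complex of free abelian groups. Hence its dual, the complex of locally finite chains on $\sX_\un$ with coefficients in $P$, is acyclic. So $\Har(P)$ is the group of locally finite top cycles of the pair $(\sX,\sX_\un)$. The simplices outside $\sX_\un$ form finitely many free orbits. Therefore summation over $\Gamma$ identifies $\Har(P)^\Gamma$ with the top homology of
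\begin{equation}\label{EqnStable}
C_*(\sX,\sX_\un)\otimes_{\bZ[\Gamma]}P.
\end{equation}

Next let $\sT$ be the Tits building of $W$. Let $\sR\subseteq\sX_\un\times\sT$ be the union of the products of closed simplices $\varsigma\times\varrho$ such that some element of $\Gamma_\varsigma\setminus\{1\}$ is the identity on the largest subspace in the flag $\varrho$. We check that both projections have contractible fibers.

The fiber over $\varsigma$ is the poset of nonzero subspaces $W'$ fixed pointwise by some element of $\Gamma_\varsigma\setminus\{1\}$. As $\Gamma_\varsigma$ is a $p$-group, we have $W^{\Gamma_\varsigma}\neq0$. The inclusions $W'\subseteq W'+W^{\Gamma_\varsigma}\supseteq W^{\Gamma_\varsigma}$ contract this poset.

The fiber over a flag with largest subspace $W'$ is the union of the $\sX^\gamma$ with $\gamma\neq1$ trivial on $W'$. It is preserved by the flow of $0\subset W'\subset W$. Choose $\gamma_0\in\Gamma\setminus\{1\}$ trivial on $W'$ and on $W/W'$. By (\ref{EqnFlow}), the flow carries any compact subset into the convex set $\sX^{\gamma_0}$. So this fiber is contractible too.

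By \cite[Corollary 1.8]{Qui}, we get $\sX_\un\simeq\sR\simeq\sT$. The Solomon--Tits theorem says that the reduced homology of $\sT$ lies in degree $r-2$ and is generated by spherical apartments. Hence the complex $C_*(\sX,\sX_\un)$ of finite free $\bZ[\Gamma]$-modules has homology only in its top degree. It therefore splits, its top homology $\St$ is projective, and the top homology of (\ref{EqnStable}) is $\St\otimes_{\bZ[\Gamma]}P$.

Finally let $b$ be a basis of $W$. For $i\neq j$, choose $a_{ij}\in F^\times$ such that the transvection $\ell_j\mapsto\ell_j+a_{ij}\ell_i$ lies in $\Gamma$. Let $\Sigma\subseteq\sX_b$ be the sphere on which the ratio of the largest to the smallest norm of the $\ell_i$ is a fixed large number. At a point on or outside $\Sigma$, take $\ell_j$ of largest norm and $\ell_i$ of smallest norm. Then this transvection fixes the point. Filtering the basis by size identifies $\Sigma$ with the spherical apartment of $b$ in $\sT$, and the same transvections show that the graph of this identification lies in $\sR$. Thus the relative classes of the $\sX_b$ correspond to the spherical apartments, and they generate $\St$.
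\end{proof}

Let $H_g$ be the $A$-module of continuous $\bF_q$-linear maps $W_\infty/\Lambda_g\to\bF_q$. The residue pairing at $\infty$ identifies it with $\Hom_A(\Lambda_g,\Omega^1_{A/\bF_q})$. Put
\[
P_g=\Hom_A(V(H_g),A).
\]
Fix a nonzero differential of $F$. Then all $P_g$ are lattices in the representation $V(W^\vee)^\vee$ of $\GL(W)$. They satisfy $\gamma P_g=P_{\gamma g}$, and $P_{gh}\subseteq P_g$ if $h$ has entries in $\hat{A}$.

\begin{dfn}\label{DfnHar}
For arbitrary $K$, let $\Har_K(V)$ be the $A$-module of families $(\chi_g)_{g\in\GL_r(\bA_f)/K}$ with $\chi_g\in\Har(P_g)$ and $\chi_{\gamma g}=\gamma\chi_g$ for $\gamma\in\GL(W)$. We define $(T_h\chi)_g=\sum_i\chi_{gh_i}$.
\end{dfn}

This module is the direct sum of the $\Har(P_g)^{\Gamma_g}$ over the components $Z_g$. By Proposition \ref{PropSteinberg} for a principal subgroup of $K$, it is finitely generated and torsion-free, hence projective.

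\subsection{Residues}

The space $\frH$ is exhausted by the affinoids on which $\max_i|z_i|$ and $\mu(z)^{-1}$ are at most a given bound. Each is cut out of a polydisc by lower bounds on finitely many $\ell\in W_\infty$. So on each of them, the rational functions whose denominators are products of elements of $W_\infty$ are dense.

These rational functions are spanned by the Laurent monomials $\ell^\nu=\prod_i\ell_i^{\nu_i}$ in bases $(\ell_i)$ of $W_\infty$. Indeed, if the factors of a denominator satisfy a relation $\ell_0=\sum_jc_j\ell_j$, we multiply repeatedly by $1=\sum_jc_j\ell_j/\ell_0$ until each term has lost one of the factors.

Let $b=(\ell_i)$ be a basis of $W_\infty$. A holomorphic $r$-form $\eta$ on $\frH$ has a Laurent expansion
\[
\eta=\sum_{\nu\in\bZ^r}a_\nu\ell^\nu\dlog b
\]
on $U(b)$. We put $\Res_b(\eta)=a_0$, as in \cite{ST}. The norms of the points of $U(b)$ lie in a single open chamber of $\sX_b$, which we denote by $\varsigma(b)$ and give the orientation of $\sX_b$. Every chamber arises in this way.

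\begin{lem}\label{LemResidue}
There is a unique $\Res(\eta)\in\Har(\Cinf)$ whose value on $\varsigma(b)$ is $\Res_b(\eta)$ for every $b$. The map $\Res$ is $\GL(W_\infty)$-equivariant and satisfies $\Res(\cC\eta)=\Res(\eta)^{1/q}$. Moreover,
\[
\Res(\dlog b)=[\sX_b],\qquad\Res(\ell^\nu\dlog b)=0\quad(\nu\neq0).
\]
\end{lem}
\begin{proof}
The identity $\Res_b(\cC\eta)=\Res_b(\eta)^{1/q}$ is clear from the expansion. Let $b'=(\ell'_i)$ be another basis. If $\nu\neq0$, a power of $\cC$ kills $\ell'^\nu\dlog b'$, so $\Res_b$ vanishes on this form.

Write $\ell'_i=\sum_jc_{ij}\ell_j$. On $U(b)$ one term of this sum, say that of index $s(i)$, is strictly larger than the others. Hence the function
\[
\dlog b'/\dlog b=\det(c_{ij}\ell_j/\ell'_i)
\]
is congruent modulo the maximal ideal to $\mathrm{sgn}(s)$ if $s$ is a permutation, and to $0$ otherwise. Its constant term lies in $\bF_q$, since $\cC$ fixes $\dlog b'$. So $\Res_b(\dlog b')$ equals $\mathrm{sgn}(s)$ or $0$ accordingly. This is the multiplicity of $\varsigma(b)$ in $[\sX_{b'}]$.

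Thus, for monomial forms, the numbers $\Res_b(\eta)$ are the values of a harmonic cocycle. This property consists of finite linear relations among the continuous functionals $\Res_b$, so it holds for all $\eta$ by density. Equivariance is immediate from the definition.
\end{proof}

\subsection{A vanishing theorem}

The following is a version in several variables of the uniqueness argument of Amice--V\'elu and Vishik, which is used in rank two in \cite{Tei}.

\begin{prop}\label{PropVanish}
Let $f$ be a holomorphic function on $\frH$ of growth $n\geq0$. If $\Res_b(\Phi f\,dz)=0$ for every basis $b$ and every homogeneous polynomial $\Phi$ of degree $n$, then $f=0$.
\end{prop}
\begin{proof}
We use induction on $r$, allowing $r=1$. In that case $|f|\leq c|z|^{-1-n}$ on $\Cinf^\times$. So $f$ is a multiple of $z^{-1-n}$, and its coefficient is the given residue.

Let $r\geq2$. Write $W_\infty=F_\infty e\oplus W'$ with $W'=F_\infty^{r-1}$, and $z=(x,y)$ accordingly. Call $\vep\in|\Cinf^\times|$ admissible for $y$ if it is not a value of $|y(\cdot)|$. For such $\vep$ and any $\lambda\in W'$, the circle $|x-y(\lambda)|=\vep$ lies in $\frH_r$. On this circle $e-\lambda$ is orthogonal to $W'$, so that
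\[
\vol(z)=\vep\,\vol(y),\qquad\mu(z)\geq\frac{\min(\vep,\mu(y))}{\max(1,\|\lambda\|)}.
\]
If $y\in\frH^\circ_{r-1}$, the circle lies in $\frH_r^\circ$, and on it
\begin{equation}\label{EqnCircle}
|f|\leq\frac{c}{\vep\,\vol(y)}\left(\frac{\max(1,\|\lambda\|)}{\min(\vep,\mu(y))}\right)^n.
\end{equation}

Let $U\subseteq W'$ be compact and open. It is a union of cosets of $\varpi^i\cO_\infty^{r-1}$ for some $i\geq0$. For admissible $\vep<|\varpi|^i\mu(y)$, it is a finite disjoint union of sets
\[
U_\lambda=\{w\in W' : |y(w-\lambda)|<\vep\}.
\]
For a polynomial $\Phi(x)$, let $I_y(U,\Phi)$ be the sum of the residues of $\Phi(x)f(x,y)dx$ on the corresponding circles. By the residue theorem in one variable, it is independent of $\vep$ and additive in $U$. We may take
\begin{equation}\label{EqnEps}
|\varpi|^{i+1}\mu(y)<\vep<|\varpi|^i\mu(y).
\end{equation}

The function $y\mapsto I_y(U,x^j)$ is holomorphic on $\frH_{r-1}$. If $f$ is a Laurent monomial, this holds because the function is a finite sum of ordinary residues at points $x=y(\lambda)$. The general case follows by density: when $y$ stays in an affinoid, (\ref{EqnEps}) keeps the circles in a fixed affinoid of $\frH_r$.

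We claim that $I_y(U,x^j)=0$ for all $U$, all $y$ and $0\leq j\leq n$. Assume this for smaller $j$, and put $f_U(y)=I_y(U,x^j)$. Then
\[
f_U(y)=\sum_\lambda I_y\bigl(U_\lambda,(x-y(\lambda))^j\bigr).
\]
By (\ref{EqnCircle}) and (\ref{EqnEps}), we get $|f_U(y)|\leq c\,\vol(y)^{-1}\mu(y)^{j-n}$ on $\frH^\circ_{r-1}$, with a constant depending on $U$. Thus $f_U$ has growth $n-j$.

Let $b'=(\ell_1,\ldots,\ell_{r-1})$ be a basis of $W'$. For large $i'$, decompose $U$ into cosets $\lambda+\varpi^{i'}\sum_s\cO_\infty\ell_s$. For $y\in U(b')$, the contribution of one coset to $f_U(y)$ is the residue on the annulus
\[
|\varpi^{i'}y(\ell_1)|<|x-y(\lambda)|<|\varpi^{i'-1}y(\ell_{r-1})|.
\]
As $y$ varies in $U(b')$, these annuli make up $U(b_\lambda)$, where
\[
b_\lambda=(\varpi^{-i'}(e-\lambda),\ell_1,\ldots,\ell_{r-1}).
\]
Hence, for a homogeneous polynomial $\Phi(y)$ of degree $n-j$,
\[
\Res_{b'}(\Phi f_U\,dy)=\sum_\lambda\Res_{b_\lambda}(x^j\Phi f\,dz)=0.
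\]
The induction hypothesis on $r$ gives $f_U=0$, which proves the claim.

Now fix $(x,y)\in\frH_r$ with $y\in\frH^\circ_{r-1}$. Take an admissible $R>\max(|x|,\mu(y))$ and put $U=\{w : |y(w)|<R\}$. For small admissible $\vep$, the Mittag-Leffler decomposition on the disc of radius $R$ reads
\[
f(x,y)=f_0(x)+\sum_\lambda\sum_{j\geq0}\frac{a_{\lambda,j}}{(x-y(\lambda))^{j+1}},\qquad a_{\lambda,j}=I_y\bigl(U_\lambda,(x-y(\lambda))^j\bigr).
\]
Here $f_0$ is the nonnegative part of the Laurent series of $f$ on the circle of radius $R$. By (\ref{EqnCircle}) with $\lambda=0$, we have $|f_0(x)|\leq c/R$ with $c$ independent of $R$. The claim gives $a_{\lambda,j}=0$ for $j\leq n$. For $j>n$, (\ref{EqnCircle}) gives $|a_{\lambda,j}|\leq c_R\,\vep^{j-n}$. Letting $\vep\to0$ and then $R\to\infty$, we obtain $f(x,y)=0$. The identity theorem finishes the proof.
\end{proof}

\begin{cor}\label{CorCartier}
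A holomorphic $r$-form $\eta$ on $\frH$ with $\cC\eta=\eta$ has residue in $\Har(\bF_q)$, and is determined by it.
\end{cor}
\begin{proof}
On $U(b)$ the coefficients of $\eta$ satisfy $a_{q\nu}=a_\nu^q$. Thus $a_0\in\bF_q$, and convergence forces $|a_\nu\ell^\nu|<1$ on $U(b)$ for $\nu\neq0$. Writing $\eta=f\,dz$, we get $|f|\vol(z)=|\eta/\dlog b|\leq1$. So Proposition \ref{PropVanish} applies with $n=0$.
\end{proof}

\subsection{Poincar\'e series}

Let $K$ be principal and $\Gamma=\Gamma_g$. For a basis $b=(\ell_i)$ of $W$ and $\nu\in\bZ_{\geq0}^r$ with sum $n$, define $f_{b,\nu}$ by
\begin{equation}\label{EqnPoincare}
f_{b,\nu}\,dz=\sum_{\gamma\in\Gamma}(\gamma\ell)^{-\nu}\dlog(\gamma b)=\sum_{\gamma\in\Gamma}\frac{\det(b)\,dz}{\prod_i(\gamma\ell_i)^{\nu_i+1}}.
\end{equation}
Since $|z(\gamma\ell_i)|\geq\|\gamma\ell_i\|\mu(z)$, the series converges uniformly on affinoids by (\ref{EqnDiscrete}). Each term is bounded by $c\,\vol(z)^{-1}\mu(z)^{-n}$, with $c$ independent of $\gamma$. By Lemma \ref{LemGrowth}, $f_{b,\nu}$ is a cusp form of weight $r+n$.

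\begin{prop}\label{PropCusp}
For any $K$, residues give a Hecke equivariant isomorphism $S_{k,m}(K)\simeq\Cinf\otimes_A\Har_K(V_{k,m})$.
\end{prop}
\begin{proof}
Put $n=k-r$. From $\bigwedge^{r-1}W^\vee=W\otimes\det^{-1}$ we get
\[
V_{k,m}(W^\vee)^\vee=(\Sym^nW)^\vee\otimes{\det}^{m-1}.
\]
For $f\in S_{k,m}(K)$, let $\chi_g$ be the cocycle with values in $\Cinf\otimes_F(\Sym^nW)^\vee$ given by $\Phi\mapsto\Res(\Phi f_g\,dz)$. Since $\gamma$ acts on $dz$ by $\det(\gamma)$, the family $(\chi_g)$ is equivariant for the twist by $\det^{m-1}$. The resulting map commutes with the $T_h$, which are given by the same formula on both sides.

By taking invariants, we may assume that $K$ is principal and work on one component. The map is injective by Lemma \ref{LemGrowth} and Proposition \ref{PropVanish}. By Lemma \ref{LemResidue}, it sends $f_{b,\nu}$ to $[b,v_\nu]$, where $(v_\nu)$ is the basis dual to the monomials $\ell^\nu$. So it is surjective by Proposition \ref{PropSteinberg}.
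\end{proof}

\section{The Eichler--Shimura isomorphism and the congruence relation}\label{SecES}

\subsection{Uniformization of the universal motive}

For a Fr\'echet space $\mathcal{E}$ over $\Cinf$ and an $\bF_q$-vector space $P$ with a countable basis $(v_i)$, let $\mathcal{E}\hot P$ be the space of series $\sum_ie_i\otimes v_i$ with $e_i\to0$. Put $\bT=\Cinf\hot A$. For $A=\bF_q[t]$ this is the Tate algebra in $t$. In general it is an affinoid Dedekind domain, flat over $\Cinf\otimes A$, with $\bT^{\sigma=1}=A$ and $\bT/\fra\bT=\Cinf\otimes A/\fra$ for $\fra\neq0$. Its maximal ideals are the $\bF_q$-algebra homomorphisms from $A$ to the valuation ring of $\Cinf$.

A crystal over $F$ is uniformizable if it is represented over $\Cinf$ by a locally free $\tau$-sheaf $\mathcal{G}$ such that
\[
\bT\otimes_A\mathcal{G}_B\to\bT\otimes_{\Cinf\otimes A}\mathcal{G},\qquad\mathcal{G}_B:=(\bT\otimes_{\Cinf\otimes A}\mathcal{G})^{\tau=1},
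\]
is an isomorphism. The Betti realization $\mathcal{G}_B$ depends only on the crystal, since nil-isomorphisms preserve $\tau$-invariants.

Let $U\subseteq\frH$ be an affinoid, mapped to $Z_g$. For $\psi\in M$, the map
\[
W_\infty/\Lambda_g\to\cO(U),\qquad w\mapsto\bigl(z\mapsto\psi(\exp_{z(\Lambda_g)}(z(w)))\bigr)
\]
is continuous and $\bF_q$-linear. It is thus an element $\Psi(\psi)$ of $\cO(U)\hot H_g$. This is the construction of Anderson's generating functions \cite{And1}. The map $\Psi$ is linear over $B\otimes A$ and transforms $\tau$ into $\sigma$. It is compatible with $\GL(W)$ and with the isogenies $\alpha$.

\begin{lem}\label{LemPsi}
The map $\Psi$ induces an isomorphism
\[
(\cO(U)\hot A)\otimes_{B\otimes A}M\simeq\cO(U)\hot H_g.
\]
Its reduction modulo a nonzero ideal $\fra$ is the restriction of additive polynomials to $E[\fra]$.
\end{lem}
\begin{proof}
The second assertion holds because $H_g/\fra H_g$ is dual to $\fra^{-1}\Lambda_g/\Lambda_g$. This restriction map is bijective at each point $z$, as $E[\fra]$ is \'etale there.

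Both sides are projective of rank $r$ over an affinoid algebra, so it suffices to prove the first assertion at each $z\in U$. Let $I\subseteq\bT$ be the ideal defined by the determinant of $\Psi$ at $z$. It is coprime to every $\fra$, and in particular nonzero. For $a\in A\setminus\bF_q$, the element $a\otimes1-1\otimes a$ kills the cokernel of $\tau$ on the fiber of $M$, and it is a unit of $\bT$. Thus $\tau$ is bijective on both sides, and $\sigma(I)=I$. The zeros of $I$ form a finite set stable under Frobenius, so they take values in $\bar{\bF}_q$. Any such point kills a nonzero ideal of $A$. Hence $I=\bT$.
\end{proof}

\subsection{The Eichler--Shimura isomorphism}

Apply $V$ to Lemma \ref{LemPsi} and dualize. The analytic sections of $\Hom(V(M),\Omega^r\otimes A)$ on $Z_g\times\mathrm{Sp}(\bT)$ are then identified with
\[
(\Omega^r(\frH)\hot P_g)^{\Gamma_g}.
\]
Under this identification $\kappa$ becomes $\cC\otimes1$, and (\ref{EqnHeckeD}) becomes $(T_h\eta)_g=\sum_i\eta_{gh_i}$. Put $N=N_{\Cinf}$. Taking residues in the first factor gives a $\bT$-linear Hecke equivariant map
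\begin{equation}\label{EqnMainRes}
\Res:\bT\otimes_{\Cinf\otimes A}N\to\bT\otimes_A\Har_K(V),
\end{equation}
which transforms $\kappa$ into $\sigma^{-1}\otimes1$. The form of the target follows from Proposition \ref{PropSteinberg} and the flatness of $\bT$.

\begin{thm}\label{ThmUnif}
The map (\ref{EqnMainRes}) is an isomorphism. The crystals $\bH^i_c(Y_K,V)$ vanish for $i\neq r-1$, the crystal $\bH_c^{r-1}(Y_K,V)$ is uniformizable, and
\[
\bH_c^{r-1}(Y_K,V)_B\simeq\Hom_A(\Har_K(V),A)
\]
compatibly with all Hecke operators.
\end{thm}
\begin{proof}
The nilpotence of a $\tau$-sheaf over $F$ can be tested over $\Cinf$. So by Proposition \ref{PropDuality}, the first assertion implies the others. To prove it, we may assume that $K$ is principal, since $\bT$ is flat and we can take invariants. We work on one component $Z_g$. Write $\Gamma=\Gamma_g$ and $P=P_g$, and let $\cD$ and $N$ denote the summands for this component.

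First we show that the rank of $N$ is at most that of $\Har(P)^\Gamma$. The module $N/\kappa N$ has finite length. Hence $\kappa$ is bijective on $N/\fra N$ for some maximal ideal $\fra\subseteq A$. By Lang's theorem,
\[
\dim_{\bF_q}(N/\fra N)^{\kappa=1}=\dim_{\Cinf}N/\fra N=\mathrm{rank}(N)\deg(\fra).
\]
The module $N/\fra N\subseteq\cD/\fra\cD$ embeds in $(\Omega^r(\frH)\otimes P/\fra P)^\Gamma$. In an $\bF_q$-basis of $P/\fra P$, the coordinates of a $\kappa$-invariant element are fixed by $\cC$. By Corollary \ref{CorCartier}, residues embed $(N/\fra N)^{\kappa=1}$ in $\Har(P/\fra P)^\Gamma$. By Proposition \ref{PropSteinberg}, this group is $A/\fra\otimes_A\Har(P)^\Gamma$. The inequality of ranks follows.

It remains to show that (\ref{EqnMainRes}) is surjective. For a basis $b$ of $W$ and $v\in P$, put
\[
\Pi=\sum_{\gamma\in\Gamma}\dlog(\gamma b)\otimes\gamma v\in(\Omega^r(\frH)\hot P)^\Gamma.
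\]
The series converges, because $\dlog(\gamma b)\to0$ and the coordinates of $\gamma v$ lie in $\bF_q$. It is fixed by $\kappa$, and $\Res(\Pi)=[b,v]$ by Lemma \ref{LemResidue}. In view of Proposition \ref{PropSteinberg}, we only have to prove $\Pi\in\bT\otimes N$.

Let $\fra\neq0$ be any ideal, and let $\Gamma'\subseteq\Gamma$ be the subgroup of level $\fra\frn$. It acts trivially on $P/\fra P$, so
\[
\Pi\equiv\sum_{\gamma\in\Gamma'\backslash\Gamma}\Bigl(\sum_{\gamma'\in\Gamma'}\dlog(\gamma'\gamma b)\Bigr)\otimes\gamma v\pmod{\fra}.
\]
By (\ref{EqnPoincare}), each inner sum is $dz$ times a cusp form of weight $r$ for $\Gamma'$. By (M1) and Lemma \ref{LemKS}, it is an algebraic form on $\Gamma'\backslash\frH$. On this finite \'etale covering the trivialization $\Psi\bmod\fra$ is also algebraic, by Lemma \ref{LemPsi}. By descent, $\Pi\bmod\fra$ lies in $\cD/\fra\cD$. Now (\ref{EqnFixed}) gives
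\begin{equation}\label{EqnModA}
\Pi\bmod\fra\in N/\fra N\qquad\text{for every }\fra\neq0.
\end{equation}

Let $B_g$ be the affine ring of $Z_g$, and realize $\cD$ as a direct summand of $(B_g\otimes A)^s$. Then $\Pi$ is an $s$-tuple of analytic functions on $Z_g\times\mathrm{Sp}(\bT)$. Choose a finite-dimensional $\Cinf$-subspace $B_0\subseteq B_g$ with $N\subseteq(B_0\otimes A)^s$. Interpolation at finitely many points gives a projection from the analytic functions on $Z_g$ onto $B_0$. Extend it $\bT$-linearly and compose it with a projection of $(B_0\otimes A)^s$ onto its direct summand $N$. We get a $\bT$-linear projection $\mathrm{pr}$ onto $\bT\otimes N$ which commutes with reduction modulo each $\fra$.

By (\ref{EqnModA}), the value of $\Pi-\mathrm{pr}(\Pi)$ at any point of $Z_g$ lies in $\bigcap_\fra\fra\bT^s=0$. Therefore $\Pi=\mathrm{pr}(\Pi)\in\bT\otimes N$, as required.
\end{proof}

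\begin{thm}\label{ThmES}
For $k\geq r$ and $m\geq k-r+1$, there is an isomorphism
\[
\Cinf\otimes_A\bH_c^{r-1}(Y_K,V_{k,m})_B\simeq S_{k,m}(K)^\vee
\]
which commutes with all Hecke operators $T_h$.
\end{thm}
\begin{proof}
Combine Theorem \ref{ThmUnif} with the dual of Proposition \ref{PropCusp}.
\end{proof}

\subsection{The congruence relation}

Let $\frp\nmid\frn$ be a maximal ideal of degree $d_\frp$, and let $A_\frp$ be the completion of $A$ at $\frp$. The rank of the crystal can drop modulo $\frp$, as it does in rank two at primes of non-ordinary reduction \cite{Boe2}. To reach every $\frp$, we prove the congruence relation on differential forms, before discarding nilpotent parts.

\begin{prop}\label{PropCong}
The operator $T_\frp$ preserves $\cD^0_{A_\frp}$ and induces $\kappa^{d_\frp}$ on $\cD^0_{k(\frp)}$.
\end{prop}
\begin{proof}
Pull-back to a principal level prime to $\frp$ commutes with both operators and is injective modulo $\frp$. So we may assume that $K$ is principal. By \S\ref{SubsecCoreDMV}, we may then work with $(r-1)$-forms on $Y=Y_{K,A_\frp}$.

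Over the generic fiber, the correspondence classifies pairs $(E,G)$ with $G\subseteq E[\frp]$ locally isomorphic to $A/\frp$. We have $p_1(E,G)=E$ and $p_2(E,G)=E/G$. Let $Y_0$ be the normalization of $Y$ in this covering along $p_1$. Represent $\alpha$ by the monic additive polynomial whose set of roots is $G$. Torsion points are integral, so $\alpha$, the quotient $E/G$ and the map $p_2$ extend over $Y_0$. Conversely, $E$ is the quotient of $E/G$ by $E[a]/G$, for any $a\in\frp$ congruent to $1$ modulo $\frn$. By the same argument $p_1$ extends to the normalization along $p_2$. Hence the two normalizations agree, and both $p_i:Y_0\to Y$ are finite.

Let $\xi$ be a generic point of the special fiber of $Y_0$. The ordinary locus is dense in the special fiber of $Y$, by the deformation theory of \cite[\S\S4--5]{Dri}; see also \cite{HY}. Extend the valuation of $\xi$ to a separable closure. Then the points of $E[\frp]$ which reduce to zero form a submodule $E[\frp]^0\simeq A/\frp$. There are two cases.

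(a) Suppose $G=E[\frp]^0$. This submodule is stable under the decomposition group. So $p_1$ is \'etale at $\xi$ with trivial residue extension, and exactly one such $\xi$ lies over each generic point of $Y_{k(\frp)}$. Near $\xi$, we identify the special fiber of $Y_0$ with an open subset of $Y_{k(\frp)}$ through $p_1$. Then $\alpha=\tau^{d_\frp}$, the map $p_2$ is the $q^{d_\frp}$-th power Frobenius morphism, and $\alpha^*$ is the linearization of $\tau^{d_\frp}$ on $V(M)$.

(b) Suppose $G\cap E[\frp]^0=0$. The pair $(E,G)$ is determined by $E'=E/G$ and the submodule $\alpha(E[\frp])\subseteq E'[\frp]$, because $E\mapsto E/E[\frp]$ is an automorphism of the generic fiber of $Y$. This submodule contains $E'[\frp]^0$, and the inertia group acts trivially on $E'[\frp]/E'[\frp]^0$. So the submodule is stable under inertia, and $p_2$ is \'etale at $\xi$.

In both cases $Y_0$ is smooth at $\xi$. We claim that in case (b) the map $p_1^*$ kills all $(r-1)$-forms modulo $\frp$. Otherwise $p_1$ is \'etale at a point $(E,G)$ of this component, with values in $\bar{k}=\overline{k(\frp)}$, at which $G$ is \'etale. Then every point of $G$ lifts to a $\frp$-torsion point on every first order deformation of $E$.

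We construct deformations from biderivations, as in \cite{Gek}. Let $M_E=\bar{k}\{\tau\}$ be the motive of $E$, and let $J$ be the kernel of $\bar{k}\otimes A\to\bar{k}$. For a $\bar{k}\otimes A$-linear map $\psi:J\to\tau M_E$, put $\delta_a=\psi(1\otimes a-a\otimes1)$. Then $\delta_{ab}=a\delta_b+\delta_a\varphi_b$. So $\varphi+\vep\delta$ is a deformation over $\bar{k}[\vep]/(\vep^2)$, which can be conjugated into the form of \S\ref{SubsecDMV} by \cite[\S5]{Dri}. For $a\in\frp$ and $x\in G$ we have
\[
(\varphi_a+\vep\delta_a)(x+\vep x')=\vep\delta_a(x).
\]
Thus all these $\delta_a$ vanish on $G$. They generate $\frp J^{-1}\tau M_E$. But $\tau M_E$ surjects onto $\Hom_{\bF_q}(G,\bar{k})$, which is free of rank one over $\bar{k}\otimes A/\frp$ and is not killed by $\frp J^{-1}$. This contradiction proves the claim.

Remove from $Y$ a nowhere dense closed subset of its special fiber. We can arrange that $p_2$ becomes a finite flat map of smooth $A_\frp$-schemes, and that the description in (a) holds on each component of that type. The trace of top forms along such a map is integral and commutes with base change. Hence $T_\frp\eta=\Tr_{p_2}(p_1^*\eta\circ\alpha^*)$ is integral there for $\eta\in\cD^0_{A_\frp}$, and it is integral on $Y$ by normality.

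Modulo $\frp$, the components of type (b) contribute zero. Those of type (a) contribute $\cC^{d_\frp}\circ\eta\circ\tau^{d_\frp}$, since the trace of Frobenius is the Cartier operator. Thus $T_\frp\eta=\kappa^{d_\frp}\eta$ on a dense open subset of the reduced scheme $Y_{k(\frp)}$, and therefore on all of it.
\end{proof}

\begin{lem}\label{LemFree}
The affine ring of $Z_{K,A_\frp}$ is a free $A_\frp$-module. Consequently, $\cD_{A_\frp}$ is a direct summand of a free $A_\frp\otimes A$-module.
\end{lem}
\begin{proof}
Choose an extension $F'/F$ of degree $r$ inside $\Cinf$ with only one place above $\infty$, and an isomorphism $z:W\simeq F'$. For each $g$, the Drinfeld module with lattice $z(\Lambda_g)$ is isogenous to a Drinfeld module of rank one for the integral closure of $A$ in $F'$. So it has a model over $\bar{F}$ with good reduction at a given place above $\frp$, and its level structure extends as well. Hence every connected component of the regular scheme $Z_{K,A_\frp}$ meets the special fiber.

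By Krull's intersection theorem, the affine ring has no nonzero divisible submodule. A countably generated torsion-free module over a complete discrete valuation ring is the direct sum of a divisible module and a free module \cite[Theorem 20]{Kap}. The lemma follows.
\end{proof}

\subsection{Galois representations}

\begin{thm}\label{ThmGalois}
For any nonzero ideal $\fra$, the group $H^i_c(Y_{K,\bar{F}},\cV_\fra)$ is zero for $i\neq r-1$ and is Hecke equivariantly isomorphic to $\Hom_A(\Har_K(V),A/\fra)$ for $i=r-1$.

Let $\frl$ be a maximal ideal, and let $\rho_\frl$ be the dual Galois representation on $A_\frl\otimes_A\Har_K(V)$. If $\frp\nmid\frn$ and $T_\frp$ is invertible on $A/\frl\otimes_A\Har_K(V)$, then $\rho_\frl$ is unramified at $\frp$ and sends the arithmetic Frobenius to $T_\frp$. This condition holds for almost all $\frp$. In particular, $\rho_\frl$ has abelian image.
\end{thm}
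\begin{proof}
For crystals with finite coefficient ring, taking $\tau$-invariants on the \'etale site is an exact functor which commutes with $Rs_!$ \cite[Chapter 10]{BP}. It sends $V(M)/\fra V(M)$ to $\cV_\fra$. The functor $Rs_!$ also commutes with derived change of coefficients \cite{BP}, and $N^\vee$ is projective. So the first assertion follows from Theorem \ref{ThmUnif}. For any algebraically closed field $L\supseteq F$, it gives an identification of Galois modules
\[
\Xi:=A/\fra\otimes_A\Har_K(V)=(N_L/\fra N_L)^{\kappa=1}\subseteq\cD^0_L/\fra\cD^0_L.
\]

Take $\fra=\frl^j$, and let $L$ be an algebraic closure of $F_\frp$, with valuation ring $\cO_L$ and residue field $\bar{k}$. By Lemma \ref{LemFree}, the module $\cD^0_{\cO_L}/\fra$ is the unit ball of a norm on $\cD^0_L/\fra$ with values in $|L|$. We have $\|\kappa\eta\|\leq\|\eta\|^{1/q}$, and $\|T_\frp\eta\|\leq\|\eta\|$ by Proposition \ref{PropCong}. Thus the elements of $\Xi$ are integral, and there is a reduction map
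\[
\Xi\to(\cD^0_{\bar{k}}/\fra)^{\kappa=1}.
\]
It commutes with $T_\frp$ and with the decomposition group. Let $\mathrm{Fr}$ be the arithmetic Frobenius, acting on $\cD^0_{\bar{k}}=\bar{k}\otimes_{k(\frp)}\cD^0_{k(\frp)}$. Proposition \ref{PropCong} gives $T_\frp=\mathrm{Fr}\circ\kappa^{d_\frp}$ there. So on the target of the reduction map, inertia acts trivially and $\mathrm{Fr}=T_\frp$.

Suppose that $T_\frp$ is invertible on $\Xi$. It then has finite order, so it preserves norms on $\Xi$. If $0\neq\eta\in\Xi$ reduces to zero, write $\eta=\beta\eta_0$ with $\|\eta_0\|=1$ and $|\beta|<1$. Then $\kappa\eta_0=\beta^{1-1/q}\eta_0$ reduces to zero, and hence so does $T_\frp\eta_0$. This gives $\|T_\frp\eta\|<\|\eta\|$, a contradiction. So the reduction map is injective, and the assertion at $\frp$ follows.

Finally take $\fra=\frl$. The finitely many nonzero elements of $\Xi$ are defined over $\bar{F}$, so they have nonzero reduction at almost all places. At these places $T_\frp$ agrees with $\mathrm{Fr}$ on $\Xi$ and is invertible. The last assertion follows from the Chebotarev density theorem, since the $T_\frp$ commute.
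\end{proof}

\subsection{The trace formula}

For a closed point $x$ of $Z_{K,k(\frp)}$, put $d_x=[k(x):k(\frp)]$. The Frobenius endomorphism of the Drinfeld module at $x$ acts on the fiber $M_x$ by the linear map $\pi_x=\tau^{d_xd_\frp}$.

\begin{thm}\label{ThmTrace}
For every $\frp\nmid\frn$, we have in $A[[X]]$
\[
\det(1-XT_\frp\mid\Har_K(V))=\prod_x\det\bigl(1-X^{d_x}V(\pi_x)\bigr)^{(-1)^r}.
\]
For $V=V_{k,m}$, the left-hand side equals $\det(1-XT_\frp\mid S_{k,m}(K))$.
\end{thm}
\begin{proof}
The last assertion is Proposition \ref{PropCusp}. Let $\Theta\in A[X]$ be the left-hand side. By Theorem \ref{ThmUnif} and base change from the perfect closure of $F$, we have $\det(1-XT_\frp\mid N_L)=1\otimes\Theta$ for every perfect field $L\supseteq F$.

Let $L$ be the perfect closure of $F_\frp$, with valuation ring $\cO_L$ and maximal ideal $\mathfrak{m}$. The localization $\cO$ of $\cO_L\otimes A$ at $\mathfrak{m}\otimes A$ is a valuation ring on which $\sigma$ is an automorphism. Its residue field is $k(\frp)\otimes F$. Let $Q$ be its fraction field, and put
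\[
\cD_\cO=\cO\otimes_{\cO_L\otimes A}\cD_{\cO_L},\qquad N_\cO=\cD_\cO\cap(Q\otimes_{L\otimes A}N_L).
\]
By Lemma \ref{LemFree}, $N_\cO$ is a saturated submodule of a finite free $\cO$-module. So it is finite free, of the same rank as $N_L$. It lies in degree zero and is stable under $\kappa$ and $T_\frp$.

The reduction $\bar{N}$ of $N_\cO$ embeds in $\cD_{k(\frp)}\otimes_AF$, and $\kappa$ is locally nilpotent on the quotient. Hence $\bar{N}$ contains $N_{k(\frp)}\otimes_AF$, and $\kappa$ is nilpotent on $\bar{N}/(N_{k(\frp)}\otimes_AF)$. By Proposition \ref{PropCong},
\[
1\otimes\Theta=\det(1-XT_\frp\mid\bar{N})=\det(1-X\kappa^{d_\frp}\mid N_{k(\frp)}).
\]
The trace formula for crystals \cite[Chapter 9]{BP} (see also \cite{And2}), applied to $s:Z_{K,k(\frp)}\to\Spec(k(\frp))$, states that
\[
\prod_x\det\bigl(1-X^{d_x}V(\pi_x)\bigr)^{-1}=\prod_i\det\bigl(1-X\tau^{d_\frp}\mid R^is_!V(M)\bigr)^{(-1)^{i+1}}.
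\]
By Proposition \ref{PropDuality}, the right-hand side is $\Theta^{(-1)^{r+1}}$. This proves the theorem.
\end{proof}

As an illustration, we evaluate the formula at a prime of degree one.

\begin{cor}\label{CorTt}
Let $A=\bF_q[t]$ and $K=\GL_r(\hat{A})$. Then
\[
\Tr(T_t\mid S_{k,m}(K))=(-1)^{(r-1)(m-1)}\sum\binom{j_1+\cdots+j_r}{j_1,\ldots,j_r}t^{m-1-j_1-\cdots-j_r}.
\]
The sum is over the nonnegative integers $j_i$ with $\sum_iij_i=k-r$ such that $j_1,\ldots,j_{r-1}$ are positive multiples of $q-1$ and $j_r\equiv m-1\bmod(q-1)$.
\end{cor}
\begin{proof}
By the coefficient of $X$ in Theorem \ref{ThmTrace}, the trace equals $(-1)^r\sum_x\Tr(V_{k,m}(\pi_x))$. Here $x$ runs over the Drinfeld modules $\varphi_t=g_1\tau+\cdots+g_r\tau^r$ with $g_i\in\bF_q$ and $g_r\neq0$. The characteristic polynomial of $\pi_x$ is $g_r^{-1}(\sum_ig_iX^i-t)$. Hence $\Tr(V_{k,m}(\pi_x))$ is the coefficient of $X^{k-r}$ in
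\[
\Bigl(\frac{(-1)^{r-1}t}{g_r}\Bigr)^{m-1}\Bigl(1-t^{-1}\sum_ig_iX^i\Bigr)^{-1}.
\]
Expand this by the multinomial theorem. The sum over each $g_i$ is $-1$ under the stated condition on $j_i$, and zero otherwise.
\end{proof}

\end{document}
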